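\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\mr}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\mcd}{{\mathcal D}}
\newcommand{\mcf}{{\mathcal F}}
\newcommand{\mcn}{{\mathcal N}}
\newcommand{\mct}{{\mathcal T}}
\newcommand{\mcu}{{\mathcal U}}
\newcommand{\mcw}{{\mathcal W}}
\newcommand{\mcx}{{\mathcal X}}

\begin{document}

\title[Recovery of Nonlinear Hyperbolic Systems]{The Recovery of Fully Nonlinear Hyperbolic Systems With One or Several Speeds From Scattering Data}
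\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the scattering data of a smooth hyperbolic system
\[
F(x,u,\nabla u,\nabla^2u)=0,\qquad x\in\mr^{1+n},\quad n\geq2,\quad u(x)\in\mr^N,
\]
which is unknown in a compact region of space-time, determine the system near a given solution, of any size, exactly up to a contact transformation. No analyticity or nondegeneracy of the nonlinear terms is assumed, so the theorem applies to quasilinear systems satisfying null conditions, such as that of timelike minimal surfaces.

The system may have several speeds, subject to an algebraic condition on the fastest one. The condition holds whenever there is a single light cone, and for generic anisotropic elastic media whose fastest wave is simple. The main step is a uniqueness theorem for linear systems of this kind with time-dependent coefficients. It allows caustics, and it recovers the slow speeds from the fastest waves alone.
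\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

When a material is probed with strong waves, the object one would like to measure is the equation that the waves obey inside it. In acoustics, elasticity and relativity this equation is quasilinear, so a wave changes the speed at which it travels, and in a crystal there are several such speeds. We show that for a large class of hyperbolic systems the scattering data determine the whole equation, up to a change of variables.

Our starting point is the work of Nathe and S\'a Barreto \cite{NatSaB}, who recover $q$ in the equation $\square u=q(x,u)((\p_tu)^2-|\nabla_{x'}u|^2)$ by letting an oscillatory wave interact with a large background solution. Nathe \cite{Nat} extended this to semilinear systems of null forms, and earlier uses of nonlinear geometric optics in inverse problems include \cite{EptSte,SaBSte}. These arguments recover a nonlinearity of a prescribed form and end with the inversion of a ray transform. For a general quasilinear system the rays belong to an unknown, time-dependent geometry.

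A second approach is the higher order linearization of Kurylev, Lassas and Uhlmann \cite{KurLasUhl}. It gives Taylor coefficients of the nonlinearity, for semilinear equations \cite{CheLuZha,LasUhlWan} and for isotropic elastic media \cite{HooUhlWan,UhlZhai}. To recover the geometry it needs some interaction coefficient to be nonzero, and null forms make the leading ones vanish. Thus Wang and Zhou \cite{WanZho} assume that a certain term is not null, and Uhlmann and Zhang \cite{UhlZha} recover quadratic forms modulo null forms.

A theorem without any such assumption has to include linear systems with time-dependent coefficients. For scalar equations, potentials are recovered in \cite{AleFeiOks,Ste}, and Oksanen, Rakesh and Salo \cite{OksRakSal} have recently proved uniqueness for two Lorentzian metrics, one of which is close to the Minkowski metric. For anisotropic elasticity see \cite{LasMaOks} and its references. We know of no uniqueness theorem in the literature for the principal part of a system with several speeds and general smooth time dependence.

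We write $x=(t,x')$ with $t=x_0$, and $\xi=(\xi_0,\eta)$ for the dual variable. Throughout, $n\geq2$ and
\[
M=(-1,T)\times\mr^n,\qquad M_-=(-1,0)\times\mr^n,
\]
where $T>0$ is arbitrary. Functions in $C_b^\infty$ are bounded with all their derivatives. We consider operators
\[
P=\sum_{\mu,\nu=0}^nA^{\mu\nu}(x)\p_\mu\p_\nu+\sum_{\mu=0}^nB^\mu(x)\p_\mu+C(x),\qquad A(x,\xi)=\sum A^{\mu\nu}(x)\xi_\mu\xi_\nu,
\]
whose coefficients are real $N\times N$ matrices in $C_b^\infty(M)$. The first hypothesis is regular hyperbolicity, see \cite{Chr,HugKatMar}.
\begin{itemize}
\item[(H1)] The matrices $A^{\mu\nu}=A^{\nu\mu}$ are symmetric. There are $c>0$ and a vector field $X=(1,X')\in C_b^\infty$ such that $A^{00}\geq c$, and $A(x,\xi)\leq-c|\xi|^2$ when $\xi\cdot X(x)=0$.
\end{itemize}
Let $H(x,\eta)$ be the largest real root $\xi_0$ of $\det A(x,\xi_0,\eta)=0$, and set
\[
\Gamma_x=\{\xi_0>H(x,\eta)\},\qquad \Sigma_x=\{\xi_0=H(x,\eta),\ \eta\neq0\},\qquad K(x,\xi)=\ker A(x,\xi).
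\]
Thus $\Sigma_x$ is the characteristic cone of the fastest waves and $K$ is their polarization space. The other two hypotheses concern only these waves.
\begin{itemize}
\item[(H2)] The dimension $k$ of $K(x,\xi)$ is the same for all $x$ and all $\xi\in\Sigma_x$.
\item[(H3)] For each $x$:
\begin{itemize}
\item[(a)] a matrix $R(\xi)$ of quadratic forms which annihilates $K(x,\xi)$ for all $\xi\in\Sigma_x$ equals $R_0A(x,\xi)$ for a constant matrix $R_0$;
\item[(b)] a matrix $S(\xi)$ of linear forms which acts on $K(x,\xi)$ as a scalar for all $\xi\in\Sigma_x$ is a linear form times the identity.
\end{itemize}
\end{itemize}
Both are automatic when $A$ is a scalar symbol times the identity, and in particular when $N=1$. Indeed $K=\mr^N$ then, a quadratic form which vanishes on a light cone is a multiple of the metric, and a linear form which does so is zero. Elastic media are discussed in Section \ref{appl}.

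A \emph{causal curve} is a Lipschitz curve $t\mapsto(t,y(t))$ such that, almost everywhere,
\begin{equation}\label{causal}
H(t,y,\eta)+\eta\cdot\dot y\geq0\quad\text{for all }\eta.
\end{equation}
We denote by $J^+(Z)$ and $J^-(Z)$ the causal future and past of $Z\subset M$, including $Z$ itself.

We now turn to nonlinear systems
\begin{equation}\label{NLS}
F(j^2u)=F(x,u,\nabla u,\nabla^2u)=0.
\end{equation}
A solution $u\in C_b^\infty(M)$ is \emph{admissible} if, on the set of 2-jets within some fixed distance of those of $u$, the function $F$ is in $C_b^\infty$ and the symbol with coefficients $A^{\mu\nu}=\p F/\p u_{\mu\nu}$ satisfies (H1)--(H3) with fixed $c$, $X$ and $k$. Let $g\in C_0^\infty(\mr^n;\mr^{2N})$ be small in $H^m$, with $m$ fixed and large. By the standard theory of the Cauchy problem, see \cite{HugKatMar} and \cite[Chapter 16]{Tay}, there is a unique smooth solution $u^g$ near $u$ on $M$ whose Cauchy data at $t=0$ differ from those of $u$ by $g$. It depends smoothly on $g$ in finite dimensional families. The scattering data consist of the map from $g$ to the outgoing wave $u^g|_{\{t>T'\}}$, where $T'<T$.

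These data cannot see a change of variables inside the medium. Let $J^1$ be the space of 1-jets $(x,u,w)$. A \emph{contact transformation} is a diffeomorphism between open subsets of $J^1$ which preserves the kernel of the $\mr^N$-valued form $\vartheta=du-\sum w_\mu dx_\mu$. It maps the graph of $j^1u$ to the graph of the 1-jet of another function, provided the image is a graph, and so it also acts on 2-jets. The simplest examples are the \emph{point transformations}, induced by changes of the variables $(x,u)$. We say that $(F_1,u_1)$ on $\mcd_1$ and $(F_2,u_2)$ on $\mcd_2$ are \emph{equivalent by} $\kappa$ if $\kappa$ is a contact transformation between neighborhoods of $j^1u_1(\mcd_1)$ and $j^1u_2(\mcd_2)$ which maps the first graph onto the second, and maps $\{F_1=0\}$ onto $\{F_2=0\}$ near the 2-jets of $u_1$ and $u_2$.

Our main result says that there is no other obstruction.

\begin{theorem}\label{main}
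Suppose that $F_1=F_2$ for $x$ outside a compact subset of $(0,T')\times\mr^n$, where $T'<T$. Let $u_1,u_2$ be admissible solutions of the two systems which agree on $M_-$. The following are equivalent:
\begin{itemize}
\item[(i)] $u_1^g=u_2^g$ in $\{t>T'\}$ for all small $g$.
\item[(ii)] $(F_1,u_1)$ and $(F_2,u_2)$ are equivalent on $M$ by a contact transformation $\kappa$ which is the identity for $x$ outside a compact subset of $[0,T']\times\mr^n$.
\end{itemize}
If $N\geq2$, or if both systems are quasilinear, $\kappa$ can be taken to be a point transformation.
\end{theorem}

One need not observe the whole outgoing wave. An \emph{observation set} is a connected open set $\mcw$ with $M_-\subset\mcw\subset M$, for example the union of $M_-$ and a thin tube around the world line of one detector.

\begin{theorem}\label{local}
Let $\mcw$ be an observation set, suppose that $F_1=F_2$ for $x\in\mcw$, and let $u_1,u_2$ be admissible solutions. Let $\mcd_j=J_j^-(\mcw)$ be the past of $\mcw$ for the linearization of $F_j$ at $u_j$. If $u_1^g=u_2^g$ on $\mcw$ for all small $g$, then $(F_1,u_1)$ on $\mcd_1$ and $(F_2,u_2)$ on $\mcd_2$ are equivalent by a contact transformation which is the identity for $x\in\mcw$. It is a point transformation if $N\geq2$ or if both systems are quasilinear.
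\end{theorem}

By finite speed of propagation, nothing can be said outside the closure of $\mcd_j$. Both theorems rest on the following one. Given a diffeomorphism $\Phi$ and a matrix function $G$, we write $\mcu_Gv=(Gv)\circ\Phi^{-1}$.

\begin{theorem}\label{linear}
Let $P_1,P_2$ satisfy {\rm(H1)--(H3)} and coincide on an observation set $\mcw$. Suppose that smooth solutions of $P_jv_j=0$ on $M$ which agree on $M_-$ also agree on $\mcw$. Let $\mcd_j=J_j^-(\mcw)$. Then there are a diffeomorphism $\Phi:\mcd_1\to\mcd_2$ and smooth invertible matrix functions $G,\Lambda$ on $\mcd_1$, all equal to the identity on $\mcw$, such that
\begin{equation}\label{conj}
P_2\,\mcu_G=\mcu_\Lambda P_1,
\end{equation}
and $v_2\circ\Phi=Gv_1$ for all such pairs of solutions. If $P_1,P_2$ depend smoothly on finitely many parameters $g$, and the hypotheses hold uniformly, then $\{(g,x):x\in\mcd_1\}$ is open and $\Phi,G$ are smooth on it.
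\end{theorem}

In Section \ref{appl} we deduce that timelike minimal surfaces determine the ambient Lorentzian metric. We also treat time-independent media, and show for instance that exterior measurements determine the smooth nonlinear stored energy of a crystal with known linear part, for small strains and up to a null Lagrangian.

Some hypothesis like (H3) is necessary. Take $P_1=\operatorname{diag}(\p_t^2-4\Delta,\p_t^2-\Delta)$, and obtain $P_2$ by making a small compactly supported change of $x$ in the second equation only. The scattering data agree, but no single $\Phi$ serves for both components. Isotropic elasticity also violates (H3) and is not covered here. We use all small incident waves, whereas \cite{NatSaB,OksRakSal} use special families, and we do not discuss stability. The transformation $\kappa$ is constructed near one solution at a time.

The proof of Theorem \ref{linear} takes several devices from \cite{OksRakSal}, which in turn builds on \cite{KriRakSen}: wave fronts with a variable delay, their smooth extension across the front, solutions of the eikonal equation as coordinates, and an exponential weight in time. Two further ideas are needed. First, we work at an earliest point of the unknown region, and reach it by rays of first arrival, along which there are no caustics. Second, we do not estimate the coefficients of $P_1-P_2$, as is done in \cite{OksRakSal}. We estimate the waves which these coefficients produce as sources. In this weaker norm the eikonal and transport equations become the pointwise algebraic relations in (H3), with no loss of derivatives and with no condition on the slower characteristics.

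\subsection{The Inverse Problem}

We first deduce the nonlinear results from Theorem \ref{linear}. Linearization about a variable solution goes back to Isakov \cite{Isa}, and the resulting solution-dependent diffeomorphism appears in the work of Sun and Uhlmann \cite{SunUhl}. The point here is that it depends only on the 1-jet of the solution.

\begin{proof}[Proof of Theorem \ref{local}]
Let $P_j^g$ be the linearization of $F_j$ at $u_j^g$. Differentiating the hypothesis in $g$ shows that solutions of $P_j^gv_j=0$ with the same compactly supported Cauchy data at $t=0$ agree on $\mcw$. By finite speed of propagation the same holds for all smooth data. Theorem \ref{linear} gives $\Phi_g$ and $G_g$ with
\begin{equation}\label{variation}
(\p_gu_2^g)(\Phi_g(x))=G_g(x)\,\p_gu_1^g(x).
\end{equation}

Fix $\bar x\in\mcd_1$. Restrict $g$ to a smooth finite dimensional family through $0$, so large that at $g=0$ the 2-jets of $\p_gu_1^g$ at $\bar x$ span all the 2-jets annihilated by $P_1^0$. The same is then true of $\p_gu_2^g$ at $\Phi_0(\bar x)$. Near $(0,\bar x)$ the maps
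\[
e_1(g,x)=j^1u_1^g(x),\qquad e_2(g,x)=j^1u_2^g(\Phi_g(x))
\]
are submersions into $J^1$, and the corresponding maps with 2-jets are submersions into $\{F_j=0\}$. By the chain rule,
\[
e_1^*\vartheta=\p_gu_1^g(x)\,dg,\qquad e_2^*\vartheta=(\p_gu_2^g)(\Phi_g(x))\,dg.
\]
So \eqref{variation} says that $e_2^*\vartheta=G\,e_1^*\vartheta$. The two forms have the same kernel $\mathcal C$, and $e_2^*d\vartheta=G\,e_1^*d\vartheta$ on $\mathcal C$. The form $d\vartheta=\sum dx_\mu\wedge dw_\mu$ is nondegenerate on $\ker\vartheta$, and $de_j$ maps $\mathcal C$ onto $\ker\vartheta$. Hence
\[
\ker de_j=\{Y\in\mathcal C:\ (e_j^*d\vartheta)(Y,Y')=0\text{ for all }Y'\in\mathcal C\},
\]
and this space does not depend on $j$. Therefore $e_2=\kappa\circ e_1$ near $(0,\bar x)$ for a local diffeomorphism $\kappa$. It preserves $\ker\vartheta$ and takes $u_1^g$ to $u_2^g$, so it takes $\{F_1=0\}$ onto $\{F_2=0\}$. It is the identity for $x\in\mcw$, where $e_1=e_2$.

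Enlarging the family does not change the germ of $\kappa$ at $j^1u_1(\bar x)$. So the maps constructed for different $\bar x$ have the same germs along the graph of $j^1u_1$ where they overlap. After a locally finite shrinking they define a local diffeomorphism near $j^1u_1(\mcd_1)$. This maps $j^1u_1(\mcd_1)$ diffeomorphically onto $j^1u_2(\mcd_2)$, and so it is injective on a smaller neighborhood.

If $N\geq2$, every contact transformation is locally a point transformation by B\"acklund's theorem \cite[Chapter 4]{Olv}. Let $N=1$, let both equations be quasilinear, and write $\kappa=(\wt x,\wt u,\wt w)$. A 2-jet $(x,u,w,S)\in\{F_1=0\}$ near $j^2u_1(\bar x)$ is that of some $u_1^g$, and
\[
D\Phi_g(x)=\p_x\wt x+\p_u\wt x\otimes w+(\p_w\wt x)S.
\]
By \eqref{conj} this map is conformal for the two principal symbols, and these do not depend on $S$. If $\xi$ is a null covector, we may replace $S$ by $S+\eps\,\xi\otimes\xi$. It follows that $I+\eps\,Y\otimes\xi$ is conformal for all small $\eps$, where $Y=(D\Phi_g)^{-1}(\p_w\wt x)\xi$. The symmetric part of $Y\otimes\xi$ is thus a multiple of the metric. Its rank is at most $2<n+1$, so it vanishes and $Y=0$. Null covectors span, so $\p_w\wt x=0$, and then $\p_w\wt u=0$ because $\kappa^*\vartheta$ is a multiple of $\vartheta$.
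\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (i). The solutions $u_1^g,u_2^g$ agree on $M_-$ by uniqueness. By finite speed of propagation they also agree for $|x'|>R$, with $R$ large and independent of $g$. (Where $F_1=F_2$, their difference solves a linear system satisfying (H1) near each boundary point of its support, which is all that the proof of Lemma \ref{speed} below requires.) Apply Theorem \ref{local} with $\mcw=M\setminus([0,T']\times\{|x'|\leq R\})$, for which $\mcd_j=M$.

Assume (ii). For small $g$, the image under $\kappa$ of the graph of $j^1u_1^g$ is the graph of the 1-jet of a function close to $u_2$. This function solves the second system, and equals $u_1^g$ for $t<0$ and for $t>T'$. Hence it is $u_2^g$, and (i) follows.
\end{proof}

\section{Progressing Wave Solutions}

In this section $P$ satisfies (H1) and (H2). So does its formal adjoint $P^*$, which has the same principal symbol. After straightening $X$, G\aa rding's inequality gives the usual energy estimates, and the smooth Cauchy problem is well posed from every slice $\{t=t_0\}$, see \cite{HugKatMar}.

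\subsection{Finite Speed of Propagation}

\begin{lemma}\label{cone}
For $\eta\neq0$, the function $H$ and the orthogonal projection $\Pi$ onto $K(x,H(x,\eta),\eta)$ are smooth, and real analytic in $\eta$. The function $H$ is convex in $\eta$ and $\ker H_{\eta\eta}=\mr\eta$. The matrix $\mathsf m=\Pi(\p_{\xi_0}A)\Pi$ is positive on $K$, and
\begin{equation}\label{scalar}
\Pi(\p_{\eta_i}A)\Pi=-H_{\eta_i}\mathsf m.
\end{equation}
If $\xi\in\Gamma_x$, then $A(x,\xi)>0$ and $\xi\cdot X>0$.
\end{lemma}

\begin{proof}
For a unit vector $a\in\mr^N$ the quadratic form $\langle A(x,\xi)a,a\rangle$ is Lorentzian by (H1). Its larger root $H_a(x,\eta)$ is the sum of a linear function and a Euclidean norm of $\eta$. In the half space $\xi\cdot X\geq0$ the form is positive exactly when $\xi_0>H_a$. Hence
\begin{equation}\label{max}
H=\max_{|a|=1}H_a,\qquad\text{and}\quad H_a=H\ \text{ if and only if }\ a\in K.
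\end{equation}
This gives the convexity, the last assertion, and $\mathsf m>0$.

Near a point of $\Sigma$ the matrix $A$ has exactly $k$ small eigenvalues. Their sum and their total spectral projection are smooth, and analytic in $\xi$. The sum vanishes on $\Sigma$ by (H2), and its $\xi_0$ derivative there is $\operatorname{tr}\mathsf m>0$. The implicit function theorem gives the regularity. For $a\in K$, \eqref{max} gives $H_{\eta\eta}\geq(H_a)_{\eta\eta}$, which identifies the kernel. Finally \eqref{scalar} follows by differentiating $A(x,H,\eta)\Pi=0$.
\end{proof}

We call \emph{rays} the projections of the solutions, with $\eta\neq0$, of
\begin{equation}\label{ham}
\dot y=-H_\eta(t,y,\eta),\qquad \dot\eta=H_y(t,y,\eta).
\end{equation}
The velocities allowed in \eqref{causal} form a uniformly bounded closed convex set, with boundary $\{-H_\eta(x,\eta)\}$ and with $X'$ in its interior. It is the image of the closed unit ball under $\omega\mapsto X'-|\omega|(H_\eta(x,\omega)+X')$. So causal curves are the trajectories of a control system which is smooth in $x$, and we may use three standard facts \cite{BrePic}. First, $J^\pm$ of an open set is open, as one sees by using the same control from nearby points. Second, uniform limits of causal curves are causal. The third is Pontryagin's maximum principle: if $y_*$ minimizes a smooth function $h$ on $\{y:(t_*,y)\in J^+(p)\}$ and $dh(y_*)\neq0$, then every causal curve from $p$ to $(t_*,y_*)$ is the ray with $(y,\eta)(t_*)=(y_*,dh(y_*))$.

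The next lemma is a form of the sharp finite speed of propagation, compare \cite{JolMetRau}.

\begin{lemma}\label{speed}
Let $v$ be a smooth solution of $Pv=0$ in an open set $W$. Through each point of $\supp v$ there is a causal curve in $\supp v$ which leaves every compact subset of $W$ in both time directions.
\end{lemma}

\begin{proof}
If $d\phi(x)\in\Gamma_x$, then by Lemma \ref{cone} condition (H1) holds near $x$ with $\phi$ as the time and $X/(X\phi)$ as the vector field. The energy estimate, after the usual convexification of the surface, gives local uniqueness across the level set of $\phi$ from either side. So if a ball touches $\supp v$ from outside at $x$, the exterior normal $\zeta$ is not in $\pm\Gamma_x$. The minimum of $\zeta\cdot(1,\dot y)$ over the allowed velocities is $\zeta_0-H(x,\zeta')$. Hence, for each sign, there is an allowed velocity with $\pm\zeta\cdot(1,\dot y)\leq0$. By the weak invariance theorem \cite[Chapter 4, Section 2]{ClaLed}, this condition on all such normals implies that from every point of the closed set $\supp v$ there starts a trajectory which stays in it.
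\end{proof}

In particular, solutions of the forward and backward Cauchy problems are supported in $J^+$, respectively $J^-$, of the supports of the data and of the source.

A \emph{past set} is an open set $O$ with $M_-\subset O=J^-(O)$. It is connected, and a solution on $O$ which vanishes on $M_-$ is zero. A \emph{tip} for $O$ is a point $p\notin O$ with $J^-(p)\setminus\{p\}\subset O$. A tip lies in the closure of $O$. If $x\notin O$, any earliest point of the compact set $J^-(x)\setminus O$ is a tip.

\begin{lemma}\label{tip}
Let $p$ be a tip for $O$ and let $B$ be a neighborhood of $p$. There is a past set $\Omega\ni p$ with $\Omega\setminus O\Subset B$. Moreover, let $W$ be either $B$ or $B\cap\{\vphi<s\}$, where $\vphi$ is continuous and nondecreasing along causal curves in $B$. Then a smooth solution in $W$ which vanishes on $W\cap O$ vanishes on $W\cap\Omega$.
\end{lemma}

\begin{proof}
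Let $\Omega=M_-\cup J^-(\{|x-p|<r\})$. As $r\to0$, the points of $\Omega\setminus O$ can accumulate only in $J^-(p)\setminus O=\{p\}$, so a small $r$ will do. A past directed causal curve in the support of the solution, starting in $\Omega$, would stay in $\Omega\setminus O$ and hence in a compact subset of $W$. This contradicts Lemma \ref{speed}.
\end{proof}

\subsection{First Arrivals}

We say that $q=(t_*,y_*)$ is a \emph{first arrival} for a closed set $\mcf\subset M$, with center $y_c\neq y_*$, if $y_*$ is a point of $\{y:(t_*,y)\in\mcf\}$ nearest to $y_c$. For $\la>0$ and $\ell\in\mr^n$ we then set
\[
h_\ell(y)=|y-y_c|^2-|y_*-y_c|^2+\la|y-y_*|^2+\ell\cdot(y-y_*).
\]

\begin{lemma}\label{phase}
Let $q\neq p$ be a first arrival for $J^+(p)$. There is exactly one causal curve $\gamma$ from $p$ to $\{t=t_*,\ h_0\leq0\}$. For all but finitely many $\la>0$ there is a neighborhood $\mathcal V$ of $\gamma$ in which, for all small $\ell$, the problem
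\[
\p_t\vphi_\ell=H(x,\nabla_{x'}\vphi_\ell),\qquad \vphi_\ell(t_*,\cdot)=h_\ell
\]
has a smooth solution with $\nabla_{x'}\vphi_\ell\neq0$. The map $\ell\mapsto\nabla_{x'}\vphi_\ell(p)$ is a local diffeomorphism.
\end{lemma}

\begin{proof}
On the slice of $J^+(p)$ we have $h_0\geq\la|y-y_*|^2$, and $dh_0(y_*)=2(y_*-y_c)\neq0$. By the maximum principle $\gamma$ is the ray with terminal value $(y_*,dh_0(y_*))$, and it does not depend on $\la$. Let $(y,\eta)(t,z)$ solve \eqref{ham} with the value $(z,dh_0(z))$ at $t_*$. By the method of characteristics, $\vphi_\ell$ exists if $\p_zy(t,y_*)$ is invertible for $t(p)\leq t\leq t_*$.

Suppose that $t_f>t(p)$ is the largest time at which this fails. For $t>t_f$ the solution $\vphi_0$ is smooth near $\gamma(t)$. It vanishes at $\gamma(t)$ and is nonnegative on $J^+(p)$ nearby, because it is constant on rays and rays are causal. Choose a smooth unit vector $a(t)\in K$ along the ray, and consider the Lorentzian metric with dual form $\langle A(t,y,\xi)a(t),a(t)\rangle$. By \eqref{max} its causal curves are causal for $P$. The curve $\gamma$ is one of them, since $H_\eta=(H_{a(t)})_\eta$ along the ray. The solid future cone of $\gamma(t_f-\eps)$ for this metric therefore lies in $J^+(p)$ and contains $\gamma(t)$. If $\eps$ is small, its slices for $t$ near $t_f$ are smoothly varying domains with smooth boundary. So $\gamma(t)$ lies in a closed ball of fixed radius contained in the slice of $J^+(p)$. Consequently, for $t>t_f$ near $t_f$,
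\begin{equation}\label{lower}
\nabla_{x'}^2\vphi_0(\gamma(t))(Y,Y)\geq-C|Y|^2\quad\text{if }\eta(t)\cdot Y=0.
\end{equation}

Let $(Y,\Xi)(t)$ be a nonzero directional derivative of $(y,\eta)(t,z)$ at $z=y_*$ with $Y(t_f)=0$. By homogeneity $\eta\cdot Y$ is constant, hence zero, and $\Xi=\nabla_{x'}^2\vphi_0\,Y$ for $t>t_f$. The linearization of \eqref{ham} gives
\[
\Xi\cdot Y=-(t-t_f)\,H_{\eta\eta}\bigl(\Xi(t_f),\Xi(t_f)\bigr)+O((t-t_f)^2).
\]
Comparing with \eqref{lower} and using Lemma \ref{cone}, we see that $\Xi(t_f)$ is a multiple of $\eta(t_f)$. But $(0,\eta(t))$ solves the linearized equations, so $Y\equiv0$. This is a contradiction, since $Y(t_*)\neq0$.

At $t=t(p)$ we have $\p_zy=\mathcal A+2(1+\la)\mathcal B$, where $(\mathcal A,\mathcal B)$ is the first block row of a symplectic matrix independent of $\la$. Since $(\mathcal A+i\mathcal B)(\mathcal A+i\mathcal B)^*=\mathcal A\mathcal A^T+\mathcal B\mathcal B^T>0$, the determinant of $\p_zy$ is a nonzero polynomial in $\la$. We exclude its roots.

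Finally, follow \eqref{ham} from a covector at $p$ to its value $(y,\eta)$ at $t_*$, and form $\eta-dh_0(y)$. This is a smooth left inverse of $\ell\mapsto\nabla_{x'}\vphi_\ell(p)$.
\end{proof}

By \eqref{causal}, $\vphi_\ell$ is nondecreasing along causal curves in $\mathcal V$. We now use the classical progressing wave expansion \cite{Lax} to construct waves which, near $p$, are supported in $\{\vphi_\ell\leq s\}$. We average over the delay $s$ in order to deal with smooth solutions only.

\begin{prop}\label{waves}
In the setting of Lemma \ref{phase} there are neighborhoods $B$ of $p$ and $B_*$ of $y_*$, and an open interval $I\ni0$, with the following property. Let $\ell$ be small, $\vphi=\vphi_\ell$, and let $b\in C_0^\infty(B_*)$ take values in $K(x,d\vphi)$ at $x=(t_*,y)$. Then $\vphi(B)\subset I$, and there is $U\in C^\infty(B\times I)$ such that
\begin{equation}\label{U}
PU=0\ \text{ for }s\geq\vphi(x),\qquad U(x,\vphi(x))=0,\qquad a_0(x):=\p_sU(x,\vphi(x))\in K(x,d\vphi).
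\end{equation}
Here $a_0(x)$ is the image, under a linear isomorphism independent of $b$, of the value of $b$ at the end of the ray through $x$. For each $\theta\in C_0^\infty(I)$ there is a smooth solution $z^\theta$ of $Pz=0$ on $M$, whose Cauchy data at $t_*$ are supported in $\supp b$, such that
\begin{equation}\label{ztheta}
z^\theta(x)=\int_{\vphi(x)}^\infty U(x,s)\theta(s)\,ds,\qquad x\in B.
\end{equation}
If this applies to two operators which coincide near $q$, with the same $h_\ell$ and $b$ but possibly different points $p$, the Cauchy data of $z^\theta$ can be taken to be the same for both.
\end{prop}

\begin{proof}
For a function $\chi$ of one variable,
\begin{equation}\label{expand}
P\bigl(a\,\chi(s-\vphi)\bigr)=\chi''A(x,d\vphi)a-\chi'[P,\vphi]a+\chi Pa.
\end{equation}
We therefore solve, in the strip $t(p)-\eps\leq t\leq t_*$,
\[
A(x,d\vphi)a_i=[P,\vphi]a_{i-1}-Pa_{i-2},\qquad i\geq0,\quad a_{-1}=a_{-2}=0.
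\]
The $i$th equation determines $(1-\Pi)a_i$. The solvability condition for the next one is $\Pi([P,\vphi]a_i-Pa_{i-1})=0$. By \eqref{scalar}, the principal part of $\Pi[P,\vphi]\Pi$ is $\mathsf m(\p_t-H_\eta\cdot\nabla_{x'})$, so this is a linear ordinary differential equation for $\Pi a_i$ along the rays. We prescribe $a_0=b$, and $\Pi a_i=0$ for $i\geq1$, at $t=t_*$. All the $a_i$ are supported in the union of the rays ending on $\supp b$, which lies in $\mathcal V$.

By Borel's lemma there is a smooth function $U'(x,s)$, supported over the same set, with Taylor series $\sum a_i(s-\vphi)^{i+1}/(i+1)!$ at $s=\vphi$. For two operators we use the same cutoffs in Borel's lemma. Let $z'=U'1_{\{s\geq\vphi\}}$. By \eqref{expand}, $r=Pz'$ is smooth in $(x,s)$ and vanishes for $s\leq\vphi$. Let $e(x,s)$ be the smooth solution of $Pe=r$ with zero Cauchy data at $t_*$. Since $\vphi$ is constant on rays, $r(\cdot,s)$, and hence $e(\cdot,s)$, is supported in $J^-(\{t=t_*,\ h_\ell\leq s\})$.

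If $(x,s,\ell)$ is close to $(p,0,0)$, every causal curve from $x$ to $\{t=t_*,\ h_\ell\leq s\}$ lies in $\mathcal V$, because any limit of such curves is $\gamma$. If there is such a curve, it follows that $\vphi(x)\leq s$. So, with $I$ and then $B$ small, $e=0$ on the part of $B\times I$ where $s\leq\vphi(x)$. We set $U=U'-e$ and $z^\theta=\int(z'-e)\theta\,ds$. The latter is a smooth solution in the strip, and extends to $M$.
\end{proof}

\begin{cor}\label{separate}
{\rm(a)} If $q\neq p$ is a first arrival for $J^+(p)$, there is a smooth solution with $z(p)\neq0$ whose Cauchy data at $t_*$ are supported in any given neighborhood of $y_*$.

{\rm(b)} Given two distinct points of $M$, some solution vanishes at exactly one of them.
\end{cor}

\begin{proof}
For (a), take $\ell=0$ and $b(y_*)\neq0$, so that $U(p,s)\neq0$ for small $s>0$. Part (b) is clear for simultaneous points. Otherwise let them be $p$ and $(t_*,\bar y)$, with $t_*>t(p)$. The slice of $J^+(p)$ at $t_*$ is compact and has more than one point. A point $y_*$ of it farthest from $\bar y$ differs from $\bar y$, and is a first arrival with center $2y_*-\bar y$. Now apply (a).
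\end{proof}

\section{From Progressing Waves to the Operator}

\subsection{Energy Estimates}

Let $Q$ satisfy (H1) and (H2), let $p$ be a tip for a past set $O$, let $B$ be a small ball about $p$, and let $\Omega$ be given by Lemma \ref{tip}. We denote by $\mcx$ the space of restrictions to $\Omega$ of functions in $C_0^\infty(B)$ which vanish on $O$. They may be scalar, vector or matrix valued, and $Q$ acts on matrices column by column. Since $\Omega\setminus O\Subset B$, every smooth function on $B$ which vanishes on $O$ defines an element of $\mcx$. For $\tau\geq1$ we set
\[
\|w\|=\|e^{-\tau t}w\|_{L^2(\Omega)}.
\]
Constants will be independent of $\tau$.

\begin{lemma}\label{energy}
The map $Q:\mcx\to\mcx$ is bijective. If $L$ is a first order differential operator and $\Theta$ is a matrix function, both smooth near $\overline B$, then for $w,f\in\mcx$,
\begin{gather}
\|Q^{-1}Lw\|\leq C\tau^{-1}\|w\|,\label{gain}\\
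\|Q^{-1}(f\Theta)-(Q^{-1}f)\Theta\|\leq C\tau^{-1}\|Q^{-1}f\|.\label{module}
\end{gather}
\end{lemma}

\begin{proof}
If $f$ vanishes on $O$, so does the forward solution of $Qw=f$. Thus $Q$ is onto, and it is injective because $\Omega$ is a past set. For $\psi\in C_0^\infty(\Omega)$, let $v$ solve $Q^*v=\psi$ and vanish near $t=T$. Then $v$ is supported in $\Omega$, and
\[
\sum_{|\beta|\leq1}\|\p^\beta v(t)\|_{L^2(\mr^n)}\leq C\int_t^T\|\psi(t')\|_{L^2(\mr^n)}\,dt'.
\]
Multiplying by $e^{\tau t}$ and using Young's inequality, we obtain
\[
|\langle Q^{-1}Lw,\psi\rangle|=|\langle w,L^*v\rangle|\leq C\tau^{-1}\|w\|\,\|e^{\tau t}\psi\|_{L^2},
\]
which is \eqref{gain}. If $w=Q^{-1}f$, then $Q(w\Theta)=f\Theta+Lw$ with $L$ of first order, so \eqref{module} follows from \eqref{gain}.
\end{proof}

\subsection{Uniqueness Near a Tip}

A \emph{front} at $p$ for an operator $Q$, with principal symbol $A$, is a pair $(V,\vphi)$ such that $\vphi(x)$ is smooth near $p$, $V(x,s)$ is smooth near $(p,\vphi(p))$, and
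\[
QV(\cdot,s)=0,\qquad V(x,\vphi(x))=0,\qquad a_0\neq0,\qquad A(x,d\vphi)a_0=0.
\]
Here $a_i(x)=\p_s^{i+1}V(x,\vphi(x))$. In contrast with \eqref{U}, the equation is required on both sides of $s=\vphi$. Evaluating it at $s=\vphi$ with the help of \eqref{expand} gives
\begin{equation}\label{transport}
A(x,d\vphi)a_1=[Q,\vphi]a_0.
\end{equation}

We call a finite set $\xi^0,\dots,\xi^m\in\Sigma_p$ \emph{determining} if $\xi^0,\dots,\xi^n$ are linearly independent and both parts of (H3) hold at $p$ with $\Sigma_p$ replaced by this set. If (H3) holds, every nonempty open subset of $\Sigma_p$ contains a determining set. Indeed, the conditions in (H3) read $R\Pi=0$ and $kS\Pi=\operatorname{tr}(S\Pi)\Pi$. They are real analytic on the connected manifold $\Sigma_p$, and linear in $R$ and $S$, which range over finite dimensional spaces. Also, no open subset of $\Sigma_p$ lies in a hyperplane, since $H_{\eta\eta}\neq0$.

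\begin{prop}\label{key}
Let $Q$ satisfy {\rm(H1)} and {\rm(H2)}, and let $p$ be a tip for $O$. Let $\wt Q$ be a smooth second order operator near $p$ which equals $Q$ on $O$ and has the same coefficient of $\p_t^2$. Suppose that near $p$:
\begin{itemize}
\item[(i)] $QE=\wt QE=0$ for an invertible matrix function $E$;
\item[(ii)] there are fronts $(V^{ir},\vphi^i)$ for $Q$ and $(\wt V^{ir},\wt\vphi^i)$ for $\wt Q$, with $0\leq i\leq m$ and $1\leq r\leq k$, which agree for $x\in O$;
\item[(iii)] the covectors $\xi^i=d\vphi^i(p)$ form a determining set, and the vectors $a_0^{ir}(p)$, $1\leq r\leq k$, span $K(p,\xi^i)$;
\item[(iv)] $\vphi^i=\wt\vphi^i$ for $0\leq i\leq n$.
\end{itemize}
Then $\wt Q=Q$ near $p$.
\end{prop}

\begin{proof}
Since $p\in\overline O$, the quantities with and without a tilde have the same jets at $p$. We take $B$ small, and write
\[
D=Q-\wt Q=\sum_{|\beta|\leq2}D_\beta\p^\beta,\qquad R_\beta=Q^{-1}D_\beta,\qquad \mcn=\sum_{|\beta|\leq2}\|R_\beta\|.
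\]
We set $D^{(j)}(\xi)=\sum_{|\beta|=j}D_\beta\xi^\beta$ and define $R^{(j)}(\xi)$ in the same way. We will show that $\mcn\leq C\mcn/\tau$. For large $\tau$ this gives $R_\beta=0$, and hence $D_\beta=0$, in $\Omega$.

\emph{Step 1: the fronts.} Fix $i,r$ and omit them. We have $Q(V-\wt V)=-\sum D_\beta\p^\beta\wt V$. By \eqref{module}, $\|\p_s^j(V-\wt V)(\cdot,s)\|\leq C\mcn$ for $j\leq3$, uniformly for $s$ in a small compact interval $I_0$ centered at $\vphi(p)$. By Sobolev's inequality in $s$, the function
\[
\varrho(x)=\max_{j\leq2}\,\max_{s\in I_0}|\p_s^j(V-\wt V)(x,s)|
\]
satisfies $\|\varrho\|\leq C\mcn$. We may assume that $\langle\p_sV,a_0(p)\rangle\geq c>0$ on $B\times I_0$, and that $\vphi,\wt\vphi$ map $B$ into $I_0$. Since $V(x,\vphi)=\wt V(x,\wt\vphi)=0$,
\[
|\wt\vphi-\vphi|\leq C|V(x,\wt\vphi)|\leq C\varrho,
\]
and then $|\wt a_0-a_0|+|\wt a_1-a_1|\leq C\varrho$. Thus $w=(\wt\vphi-\vphi,\,\wt a_0-a_0,\,\wt a_1-a_1)\in\mcx$ satisfies $\|w\|\leq C\mcn$. Below, $L$ denotes various linear first order operators with smooth coefficients. By \eqref{gain},
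\begin{equation}\label{small}
\|Q^{-1}Lw\|\leq C\mcn/\tau.
\end{equation}

\emph{Step 2: the second order terms.} The last condition in the definition of a front gives
\[
D^{(2)}(d\wt\vphi)\wt a_0=A(x,d\wt\vphi)\wt a_0-A(x,d\vphi)a_0=Lw.
\]
We apply $Q^{-1}$ and use \eqref{module} and \eqref{small} to find
\[
\|R^{(2)}(d\wt\vphi^i)\wt a_0^{ir}\|\leq C\mcn/\tau\quad\text{for all }i,r.
\]
The polynomial $R^{(2)}(\xi)$ has no $\xi_0^2$ term. By (iii) and (H3)(a), the linear map $R\mapsto(R(d\wt\vphi^i)\wt a_0^{ir})_{i,r}$ is injective on such polynomials at $x=p$. It is therefore uniformly bounded below for $x\in B$, and
\begin{equation}\label{second}
\|R_\beta\|\leq C\mcn/\tau,\qquad |\beta|=2.
\end{equation}

\emph{Step 3: the first order terms.} Using \eqref{transport} for both operators, we have
\[
\begin{split}
[D,\wt\vphi]\wt a_0-D^{(2)}(d\wt\vphi)\wt a_1
&=[Q,\wt\vphi]\wt a_0-[Q,\vphi]a_0-A(x,d\wt\vphi)\wt a_1+A(x,d\vphi)a_1\\
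&=[Q,\wt\vphi-\vphi]\wt a_0+Lw\\
&=Q\bigl((\wt\vphi-\vphi)\wt a_0\bigr)+Lw.
\end{split}
\]
Thus the second derivatives of $w$ occur only through $Q$ itself. The left side is $D^{(1)}(d\wt\vphi)\wt a_0+\sum_{|\beta|=2}D_\beta\Theta_\beta$ with smooth $\Theta_\beta$. We apply $Q^{-1}$ and use \eqref{module}, \eqref{small} and \eqref{second}:
\[
\|R^{(1)}(d\wt\vphi^i)\wt a_0^{ir}-(\wt\vphi^i-\vphi^i)\wt a_0^{ir}\|\leq C\mcn/\tau.
\]
Consider the linear map
\[
(S,f_0,\dots,f_m)\longmapsto\bigl(S(d\wt\vphi^i)\wt a_0^{ir}-f_i\wt a_0^{ir}\bigr)_{i,r},
\]
where $S$ is a matrix of linear forms and the $f_i$ are scalars with $f_0=\dots=f_n=0$. It is injective at $p$. Indeed, by (iii) and (H3)(b), an element of its kernel has $S(\xi)=l(\xi)I$ and $f_i=l(\xi^i)$, and $l=0$ because it vanishes on a basis. So the map is uniformly bounded below on $B$. By (iv) we may apply it with $f_i=\wt\vphi^i-\vphi^i$, and we obtain \eqref{second} for $|\beta|=1$.

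\emph{Step 4: the zeroth order term.} By (i), $D_0=-\sum_{\beta\neq0}D_\beta(\p^\beta E)E^{-1}$. Hence \eqref{module} gives \eqref{second} for $\beta=0$ as well, and $\mcn\leq C\mcn/\tau$.
\end{proof}

\subsection{The Proof of Theorem \ref{linear}}

For a smooth solution $v$ of $P_1v=0$ on $M$, let $\mct v$ be the solution for $P_2$ which equals $v$ on $M_-$. The map $\mct$ is bijective. We write $x_1\sim x_2$ if there is a matrix $G$ such that
\[
(\mct v)(x_2)=Gv(x_1)\quad\text{for all solutions }v.
\]
The matrix $G$ is unique and invertible, because solutions take arbitrary values at a point. By Corollary \ref{separate}(b) each of the points $x_1,x_2$ determines the other, and we write $x_2=\Phi(x_1)$. By hypothesis $\Phi$ and $G$ are the identity on $\mcw$. In particular $\Phi(x)\in\mcw$ only if $x\in\mcw$.

\begin{lemma}\label{graph}
The relation $\sim$ is closed in $M\times M$. Near each of its points it is contained in the graph of a diffeomorphism, and $G$ is the restriction of a smooth function. For smooth families of operators the relation is closed jointly with the parameters, and these local maps depend smoothly on them.
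\end{lemma}

\begin{proof}
Let $(p_1,p_2)$ be in the closure of the relation, and let $E$ be a matrix solution with $E(p_1)=I$. For related points near $(p_1,p_2)$ we have $G=(\mct E)(x_2)E(x_1)^{-1}$. This has a limit, so $p_1\sim p_2$ and $(\mct E)(p_2)$ is invertible. For these points and all $v$,
\[
(E^{-1}v)(x_1)=((\mct E)^{-1}\mct v)(x_2).
\]
We can choose $n+1$ solutions $v$ so that the first components on the left are coordinates near $p_1$. Another choice gives coordinates near $p_2$ on the right, and a generic linear combination of the two choices does both. Equating the coordinates defines the diffeomorphism. For families, keep the Cauchy data of these solutions fixed.
\end{proof}

Let $O$ be the union of all past sets for $P_1$ on which $\Phi$ is defined and continuous. It is itself such a set. By Lemma \ref{graph}, $\Phi$ is a diffeomorphism of $O$ onto an open set and $G$ is smooth on $O$. We will show that $\mcd_1\subset O$.

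\emph{Step 1: the operators on $O$.} The operator $v\mapsto(P_2\mcu_Gv)\circ\Phi$ on $O$ annihilates all solutions of $P_1v=0$. Subtract $\Lambda P_1$ from it, with $\Lambda$ chosen to remove the $\p_t^2$ term. All other derivatives of order at most two of a solution can be prescribed at a point, so the difference is zero. This proves \eqref{conj} on $O$. The matrix $\Lambda$ is invertible because $P_2\mcu_Gv$ takes arbitrary values at a point. Transposing, we obtain
\begin{equation}\label{adjoint}
P_2^*\,\mcu_{\Lambda^\dagger}=\mcu_{G^\dagger}P_1^*\quad\text{on }O,\qquad\text{where } G^\dagger=|\det D\Phi|^{-1}(G^T)^{-1}.
\end{equation}
The operation $\dagger$ is an involution. Since $O$ is a past set, smooth solutions of $P_j^*z_j=0$ which agree on $M_-$ satisfy
\begin{equation}\label{match}
z_2\circ\Phi=\Lambda^\dagger z_1\quad\text{on }O.
\end{equation}

\emph{Step 2: waves sent backward from $\mcw$.} Let $z_j$ be smooth solutions of $P_j^*z_j=0$ with the same Cauchy data at a time $t_*>0$, supported in a compact set $Z\subset\mcw$, and let $\hat z_j=z_j1_{\{t<t_*\}}$. We claim that
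\begin{equation}\label{back}
\hat z_2\circ\Phi=\Lambda^\dagger\hat z_1\quad\text{on }O.
\end{equation}
The distribution $f=P_j^*\hat z_j$ is supported in $Z$ and does not depend on $j$. For $\psi\in C_0^\infty(M_-)$, the forward solutions of $P_jv_j=\psi$ have the same Cauchy data at $t=0$, so they agree near $Z$ by hypothesis. Since $\langle\hat z_j,\psi\rangle=\langle f,v_j\rangle$, we get $\hat z_1=\hat z_2$ on $M_-$. Now $\hat z_1-(\Lambda^\dagger)^{-1}\hat z_2\circ\Phi$ is a smooth solution for $P_1^*$ on $O\setminus Z$, by \eqref{adjoint}. It vanishes near $O\cap Z$, where the operators and the data coincide and $\Phi,\Lambda$ are the identity. It also vanishes on $M_-$, so it vanishes on $O$.

\emph{Step 3: a pair of corresponding points.} Suppose that $\mcd_1\not\subset O$, and let $p_1\in\mcd_1$ be a tip for $O$. It suffices to show that $\Phi$ is defined and continuous near $p_1$. Indeed, Lemma \ref{tip} then gives a past set $O\cup\Omega$ which contradicts the maximality of $O$. If $p_1\in\mcw$ there is nothing to prove, so assume that $p_1\notin\mcw$.

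The closed set $\mcf=J_1^+(p_1)$ meets $\mcw$ but not $M_-$. As $\mcw$ is connected, it contains a boundary point $q_0$ of $\mcf$. Since $q_0\neq p_1$, the set $\mcf$ contains a causal curve which passes through $q_0$ in both directions. Take $(t_*,y_c)\notin\mcf$ very close to $q_0$, and a nearest point of $\mcf$ in the same slice. This gives a first arrival for $\mcf$ which lies in $\mcw$.

By Corollary \ref{separate}(a) we can now choose $z_1$ in Step 2 with $\hat z_1\neq0$ near $p_1$. By \eqref{back}, $\Phi(x)\in J_2^-(Z)$ for all $x\in O$ near $p_1$. Also $\Phi(x)=x$ if $\Phi(x)\in M_-$. So these points $\Phi(x)$ stay in a compact subset of $M$. As $\sim$ is closed and $p_1$ is related to at most one point, there is $p_2$ such that
\[
p_1\sim p_2,\qquad \Phi(x)\to p_2\ \text{ as }\ O\ni x\to p_1.
\]
We have $p_2\notin\mcw$. By Lemma \ref{graph}, $\Phi$ agrees on $O$ near $p_1$ with a diffeomorphism between neighborhoods of $p_1$ and $p_2$.

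\emph{Step 4: a common first arrival.} The argument just given, applied to $\mcf=J_1^+(p_1)\cup J_2^+(p_2)$, gives a first arrival $q\in\mcw$ for this union. We claim that $q$ belongs to both sets. Suppose that it lies in $J_1^+(p_1)$ only. By Corollary \ref{separate}(a) we can choose $z_1$ with $\hat z_1\neq0$ near $p_1$ and with $Z$ disjoint from $J_2^+(p_2)$. Then $\hat z_2=0$ near $p_2$, which contradicts \eqref{back}. The other case is the same with the indices exchanged. Thus $q$ is a first arrival for both sets, with the same center.

\emph{Step 5: corresponding fronts.} Choose $\la$ which is allowed in Lemma \ref{phase} for both operators. Apply Proposition \ref{waves} to $P_1^*$ at $p_1$ and to $P_2^*$ at $p_2$, with the same $\ell$ and the same $b$, which we take nonzero in a fixed neighborhood of $y_*$. Let $(U_j,\vphi_j)$ be the results. Equations \eqref{ztheta} and \eqref{back} hold for every $\theta$, so
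\[
U_2(\Phi(x),s)\,1_{\{s>\vphi_2(\Phi(x))\}}=\Lambda^\dagger(x)\,U_1(x,s)\,1_{\{s>\vphi_1(x)\}}
\]
for $x\in O$ near $p_1$ and $s\in I$. The leading amplitudes are nonzero, so $\vphi_2\circ\Phi=\vphi_1$ there.

Let $V_2(\cdot,s)$ be a solution for $P_2^*$ on $M$, smooth in $(x,s)$, whose Cauchy data at the time $t(p_2)-\eps$ agree with those of $U_2(\cdot,s)$ near $J_2^-(p_2)$. If $\eps$ is small, Lemma \ref{speed} and the monotonicity of $\vphi_2$ show that $V_2=U_2$ near $p_2$ where $s\geq\vphi_2$. Let $V_1(\cdot,s)$ be the solution for $P_1^*$ which equals $V_2(\cdot,s)$ on $M_-$. By \eqref{match},
\[
V_2(\Phi(x),s)=\Lambda^\dagger(x)V_1(x,s),\qquad x\in O.
\]
Hence $V_1=U_1$ on $O\cap\{\vphi_1<s\}$ near $p_1$. By Lemma \ref{tip}, $V_1=U_1$ where $s\geq\vphi_1$ in a full neighborhood of $p_1$, independent of $s$. By \eqref{U}, $(V_j,\vphi_j)$ is a front for $P_j^*$ at $p_j$.

By Lemma \ref{phase}, $d\vphi_1(p_1)$ fills an open subset of $\Sigma_{p_1}$ as $\ell$ varies. Choose small $\ell_0,\dots,\ell_m$ which give a determining set, and for each of them $k$ functions $b$ which form a frame of $K$ near $y_*$. We denote the resulting fronts by $(V_j^{ir},\vphi_j^i)$.

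\emph{Step 6: the extension past $p_1$.} The functions $\vphi_1^0,\dots,\vphi_1^n$ are coordinates near $p_1$. Since $\vphi_2^i\circ\Phi=\vphi_1^i$ on $O$ near $p_1$, the last sentence of Step 3 shows that $\vphi_2^0,\dots,\vphi_2^n$ are coordinates near $p_2$. Define a local diffeomorphism $\Psi$ by
\[
\vphi_2^i\circ\Psi=\vphi_1^i,\qquad 0\leq i\leq n.
\]
It agrees with $\Phi$ on $O$. In the rest of this step $\mcu$ and $\dagger$ are formed with $\Psi$. Choose matrix solutions of $P_j^*E_j=0$ which agree on $M_-$ and are such that both $E_j(p_j)$ are invertible; as in Lemma \ref{graph}, a generic choice will do. Define $\Lambda_1$ near $p_1$ by $\Lambda_1^\dagger=(E_2\circ\Psi)E_1^{-1}$. By \eqref{match}, $\Lambda_1=\Lambda$ on $O$. Let
\[
Q^\sharp z=\bigl(P_2^*\,\mcu_{\Lambda_1^\dagger}z\bigr)\circ\Psi,
\]
and let $G_1^\dagger A_1^{00}$ be its coefficient of $\p_t^2$. By \eqref{adjoint}, $G_1^\dagger=G^\dagger$ and $Q^\sharp=G_1^\dagger P_1^*$ on $O$. The last identity holds at $p_1$ by continuity, so $G_1^\dagger$ is invertible near $p_1$, as in Step 1.

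We apply Proposition \ref{key} with $Q=P_1^*$, $\wt Q=(G_1^\dagger)^{-1}Q^\sharp$ and $E=E_1$. The fronts for $Q$ are $(V_1^{ir},\vphi_1^i)$, and those for $\wt Q$ are
\[
\wt V^{ir}=(\Lambda_1^\dagger)^{-1}\,V_2^{ir}\circ\Psi,\qquad \wt\vphi^i=\vphi_2^i\circ\Psi.
\]
All the hypotheses have been checked, so $\wt Q=Q$ near $p_1$. Transposing, $P_2\mcu_{G_1}=\mcu_{\Lambda_1}P_1$ near $p_1$. Hence, for every solution $v$ of $P_1v=0$, the function $G_1^{-1}(\mct v)\circ\Psi-v$ is a solution near $p_1$ which vanishes on $O$. By Lemma \ref{tip} it vanishes in a neighborhood of $p_1$ which does not depend on $v$. Thus $x\sim\Psi(x)$ near $p_1$, as required in Step 3. This proves that $\mcd_1\subset O$.

\emph{Step 7: conclusion.} By \eqref{conj}, $\Phi$ preserves the characteristic sets. The cone $\Gamma_x$ is the component of their complement which contains $dt$. The covector $\Phi^*dt$ is noncharacteristic on the connected set $O$ and equals $dt$ on $M_-$, so it lies in $\Gamma_x$ everywhere. Therefore $\Phi$ preserves these cones and maps causal curves to causal curves. As it fixes $\mcw$, we get $\Phi(\mcd_1)\subset\mcd_2$. Exchanging the two operators gives equality.

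Finally, consider a family of operators, and let $\bar x\in\mcd_1$ for the parameter $\bar g$. Using a fixed control, we can join each $x$ near $\bar x$, for $g$ near $\bar g$, to a fixed compact subset of $\mcw$ by a causal curve. This proves the openness. The image of the curve is causal, so $\Phi_g(x)$ stays in a compact subset of $M$. By Lemma \ref{graph} it is continuous in $(g,x)$, and therefore $\Phi$ and $G$ are smooth. This completes the proof of Theorem \ref{linear}. \qed

\section{Applications}\label{appl}

\subsection{Timelike Minimal Surfaces}

Theorems \ref{main} and \ref{local} apply to every system
\[
\sum\gamma^{\mu\nu}(x,u,\nabla u)\p_\mu\p_\nu u=f(x,u,\nabla u)
\]
with scalar coefficients $\gamma^{\mu\nu}$ satisfying (H1), whatever $f$ is. The standard quasilinear example with a null condition is the equation for the graph of $u$ to be a timelike minimal surface for a Lorentzian metric $\mathbf g$ on $M\times\mr^N$. Here $\gamma^{\mu\nu}$ is, up to sign, the inverse of the induced metric.

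\begin{cor}
Suppose that the systems in Theorem \ref{local} are the minimal surface equations of two metrics $\mathbf g_1,\mathbf g_2$ which agree for $x\in\mcw$. Then $\kappa$ is an isometry between neighborhoods of the graphs of $u_1|_{\mcd_1}$ and $u_2|_{\mcd_2}$.
\end{cor}

\begin{proof}
The equations are quasilinear, so $\kappa$ is a point transformation. By \eqref{conj} it is conformal on the graph of each $u_1^g$. At every point near the graph of $u_1$, the tangent spaces of these graphs fill an open set of timelike $(n+1)$-planes. So the null cones of $\kappa^*\mathbf g_2$ and $\mathbf g_1$ share an open piece, and $\kappa^*\mathbf g_2=e^{2\sigma}\mathbf g_1$. If a surface is minimal for two conformal metrics, the gradient of $\sigma$ is tangent to it. That gradient thus lies in an open set of planes, and vanishes. Finally $\sigma=0$ for $x\in\mcw$, and $\mcd_1$ is connected.
\end{proof}

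\subsection{Anisotropic Elastic Media}

Let $n=N=3$, and consider
\begin{equation}\label{elastic}
\rho(x)\p_t^2u=\operatorname{div}_{x'}\bigl(\p_wW(x,\nabla_{x'}u)\bigr),
\end{equation}
where $W(x,w)$ is the stored energy. The symbol is $\rho\xi_0^2-\mathbf C(\eta)$, where $\mathbf C$ is the Christoffel matrix, and (H1) with $X=(1,0)$ is uniform strong ellipticity. We assume this, and take $\rho=1$ in the following pointwise statement.

\begin{prop}\label{crystal}
Conditions {\rm(H2)} and {\rm(H3)} hold if
\begin{itemize}
\item[(1)] the largest eigenvalue of $\mathbf C(\eta)$ is simple for $\eta\neq0$;
\item[(2)] $\det(\la-\mathbf C(\eta))$ is irreducible in $\mathbb C[\la,\eta]$;
\item[(3)] every symmetric matrix $S(\eta)$ of linear forms which commutes with $\mathbf C(\eta)$ is scalar.
\end{itemize}
These hold for every cubic crystal with $c_{11}>c_{44}$ and $c_{12}+c_{44}>0$ which is not isotropic, that is, $c_{11}-c_{12}\neq2c_{44}$. Conditions {\rm(2)} and {\rm(3)} hold outside a proper algebraic subset of the space of elasticity tensors.
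\end{prop}

The generic irreducibility of the slowness surface was proved, and used to recover a tensor from that surface, in \cite{HooIlm}.

\begin{proof}
Let $a(\eta)$ span the top eigenspace. The polynomial row vectors $r(\eta)$ with $r(\eta)a(\eta)\equiv0$ span a proper subspace over the field $\mr(\eta)$, which is invariant under right multiplication by $\mathbf C$. By (2) it is zero. So no nonzero polynomial matrix in $\eta$ annihilates $a$.

In (H3)(a), subtract $R_0A$ to get $R=\xi_0R_1(\eta)+R_2(\eta)$, with $R_j$ homogeneous of degree $j$. Both $H$ and the eigenspace are even in $\eta$. Hence $R_1a=R_2a=0$, and $R=0$. In (H3)(b), write $S=\xi_0S_0+S_1(\eta)$. By the same parity argument $a$ is an eigenvector of $S_0$ and of $S_1$. So $[S_j,\mathbf C]a=0$, and $S_j$ commutes with $\mathbf C$. By (2) the symmetric matrix $\mathbf C(\eta)$ has simple spectrum for generic $\eta$, so $S_j$ is symmetric. Now (3) applies to $S_1$ and to $\eta_1S_0$.

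For a cubic crystal $\mathbf C=c_{44}|\eta|^2+\mathbf C'$, where
\[
\mathbf C'=\alpha\,\eta\eta^T+\beta\operatorname{diag}(\eta_1^2,\eta_2^2,\eta_3^2),\qquad \alpha=c_{12}+c_{44},\quad \beta=c_{11}-c_{12}-2c_{44}.
\]
We have $\alpha>0$, $\alpha+\beta>0$ and $\beta\neq0$. After conjugation by a diagonal matrix of signs, $\mathbf C'$ has positive entries in the block of indices with $\eta_i\neq0$ and vanishes elsewhere. So (1) follows from Perron's theorem. If the characteristic polynomial of $\mathbf C'$ were reducible, one root would be a quadratic form dividing $\det\mathbf C'=\beta^2(\beta+3\alpha)(\eta_1\eta_2\eta_3)^2$, hence of the form $c\eta_i\eta_j$. Permuting the coordinates would give all three roots, and they would coincide at $\eta=(1,1,1)$, contrary to (1).

For (3), let $e_i$ be the standard basis. The vector $e_3$ spans the kernel of $\mathbf C'(\eta)$ when $\eta_3=0$ and $\eta_1\eta_2\neq0$, and it spans the range when $\eta=e_3$. So it is an eigenvector of $S(\eta)$ for these $\eta$, and by linearity for all $\eta$. The same holds for $e_1$ and $e_2$, so $S$ is diagonal. As the off-diagonal entries of $\mathbf C'$ are nonzero, $S$ is scalar. Finally, the failure of (2) or (3) is an algebraic condition on the tensor, and the example shows that it is a proper one.
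\end{proof}

Condition (H2) with $k=1$ is open among symmetric symbols. So is (H3), being a maximal rank condition at a determining set. Hence $u=0$ is an admissible solution of \eqref{elastic} whenever $\rho,W\in C_b^\infty$, the medium is unstressed at rest, and its symbols at rest lie in a compact set of those described above. The nonlinear terms are arbitrary, and the two shear speeds may cross.

\subsection{Time-Independent Media}

A time-independent medium is not confined to a compact set of space-time. However, if its linear part is known, then its linearization about a wave is known until the wave arrives, and Theorem \ref{linear} still applies.

\begin{theorem}\label{static}
Let $F_1,F_2$ be independent of $t$ and equal for $x\in\mcw_0=\{|x'|>R\}$. Suppose that $0$ is an admissible solution of both systems, with $X=(1,0)$, and that they have the same linearization $P_0$ at $0$, with real analytic coefficients. Assume that for some $\eps_0>0$, all $T$ and all $f\in C_0^\infty(\mcw_0)$, smooth solutions of $F_j(j^2u_j)=f$ in $\{t<T\}$ which vanish for $t\ll0$ and satisfy $\|u_j\|_{C^2}<\eps_0$ agree in $\mcw_0$.

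Then $(F_1,0)$ and $(F_2,0)$ are equivalent on $\mr^{1+n}$ by a contact transformation which commutes with time translations and is the identity for $x\in\mcw_0$. If in addition the systems are quasilinear and do not involve the undifferentiated unknown $u$, then $\{F_1=0\}=\{F_2=0\}$ near the zero jets.
\end{theorem}

In particular, let the linear part of \eqref{elastic} be that of a known homogeneous crystal as in Proposition \ref{crystal}. Then the data determine a smooth stored energy $W(x',w)$ for all small $w$, up to a null Lagrangian.

\begin{proof}
We first note that a distribution solution $z$ for $P_0$ or $P_0^*$ on $\mr^{1+n}$ which vanishes in $\mcw_0\cap\{t<t_0\}$ is zero. Otherwise its support meets every time slice. For $t_1\ll t_0$ the function $x_1-\eps(1+(t-t_1)^2)^{1/2}$ then attains its maximum on $\supp z\cap\{t<t_0\}$. Its differential is noncharacteristic for small $\eps$ by (H1), and this contradicts Holmgren's theorem. By duality, the forward solutions of $P_0v=f$ with $f\in C_0^\infty(\mcw_0\cap\{t<t_0\})$ have Cauchy data at $t_0$ which are dense in $C^\infty(\mr^n)$.

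Fix $\bar x$. By this density there is a finite dimensional space of sources $g$ in $\mcw_0$, supported before the time of $\bar x$, whose linear responses span all the 2-jets at $\bar x$ annihilated by $P_0$. Translate time so that they are supported in $\{t>0\}$, and take $T$ so large that $\bar x$ is in the past of $\mcw=M_-\cup(M\cap\mcw_0)$. Let $u_j^g$ be the forward solutions with small source $g$, and $P_j^g$ the linearizations. These operators equal $P_0$ on $M_-$ and agree on $\mcw$. Differentiating with respect to additional sources in $\mcw_0\cap\{t<-1\}$, and using the density, we see that they satisfy the hypothesis of Theorem \ref{linear}. The variations $\p_gu_j^g$ vanish on $M_-$, and have the same source, which is supported where $\Phi_g$ and $\Lambda_g$ are the identity. So \eqref{conj} gives \eqref{variation}, and $\Phi_0$ is the identity.

The proof of Theorem \ref{local} now gives a germ $\kappa$ at the zero jet over $\bar x$. It does not change if the family or the time interval is enlarged. Enlarging the family by its small time translates shows that $\kappa$ commutes with time translations. We glue the germs over $\{t=0\}$ and extend by translation. This proves the first assertion.

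Under the additional hypothesis $\kappa$ is a point transformation, and small constants $c$ solve both systems, with linearization $P_0$. The image of $c$ under $\kappa$ is a time-independent solution $c+v$ of the second system, where $v$ is supported in $\{|x'|\leq R\}$ and is small in $C^2$. On such functions $P_0$ is elliptic, and injective by Holmgren's theorem. Hence
\[
\|v\|_{H^2(\mr^n)}\leq C\|P_0v\|_{L^2(\mr^n)}\leq C\|v\|_{C^2}\|v\|_{H^2(\mr^n)},
\]
and $v=0$. Thus $\kappa(x,c)=(\Psi_c(x),c)$ for a diffeomorphism $\Psi_c$. The linearization of $\kappa$ at $c$ has the form $z\mapsto(G_cz)\circ\Psi_c^{-1}$. It maps solutions of $P_0z=0$ to solutions and does not change them in $\mcw_0$, so by the first paragraph it fixes every solution. By Corollary \ref{separate}(b), $\Psi_c$ is the identity. Hence $\kappa$ is the identity near the zero jets.
\end{proof}

\end{document}
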